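\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\IGr}{\mathrm{IGr}}
\newcommand{\IFl}{\mathrm{IFl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\YD}{\mathrm{YD}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
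\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Kuznetsov--Polishchuk collections in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kuznetsov--Polishchuk collections on all symplectic and orthogonal Grassmannians $\IGr(k,V)$ are defined, exceptional and full over the integers. They consist of vector bundles in characteristic zero and in characteristic $p\ge \dim V-k$ (in the orthogonal case, $p\ge \dim V-k-2$). In the symplectic case this bound is sharp for odd $k\ge3$. For $k\le 4$ we also construct a full exceptional collection of vector bundles on the symplectic Grassmannian $\IGr(k,2n)$ over $\ZZ$. The proof of fullness uses a family of Clifford modules parameterized by bilinear forms.
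\end{abstract}
\maketitle

\section{Introduction}
A full exceptional collection reduces many questions about the derived category $\Db(X)$ of a variety to linear algebra, and it is most useful when its members are vector bundles. The collections of Beilinson~\cite{Bei} and Kapranov~\cite{Kap} on projective spaces, Grassmannians and quadrics are of this kind. They led to the following expectation.

\begin{conjecture}\label{conjecture}
Over an algebraically closed field of characteristic zero, every generalized flag variety $\bG/\bP$ has a full exceptional collection of equivariant vector bundles.
\end{conjecture}

For $\bG$ of type $B$, $C$ or $D$ and $\bP$ maximal, Kuznetsov and Polishchuk~\cite{KP} found an exceptional collection of the expected length. They conjectured that it is full, that it consists of vector bundles and that its blocks are strong. Fullness was proved by Fonarev~\cite{Fon} for Lagrangian Grassmannians and by Moschetti and Rampazzo~\cite{MR} for the spinor tenfold. The work closest to ours is that of Guseva and Novikov~\cite{GN}, who proved that on every symplectic Grassmannian the collection is full and consists of vector bundles. All these results assume characteristic zero, and their proofs use the Borel--Bott--Weil theorem.

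Since $\bG/\bP$ is defined over $\ZZ$, one can ask the same questions in any characteristic. In type $A$, collections of vector bundles were constructed by Buchweitz, Leuschke and Van den Bergh~\cite{BLV} over any field, and by Efimov~\cite{Ef} over $\ZZ$. Samokhin and van der Kallen~\cite{SvdK} constructed a full exceptional collection on every $\bG/\bP$ over $\ZZ$; see~\cite{AS} for twisted forms. Their objects are defined as complexes, and their theorem does not provide vector bundles.

\subsection{The main result}
Let $\bG$ be the split simply connected group over $\ZZ$ of type $B_n$, $C_n$ or $D_n$, and let $V$ be its standard representation. Let $1\le k\le n$, with $k\le n-2$ in type $D_n$. (The spinor varieties of type $D_n$ appear as the case $k=n-1$ of type $B_{n-1}$.) We denote by $X=\IGr(k,V)$ the Grassmannian of isotropic subspaces of rank $k$, and put
\[
h\coloneqq \rk V\quad\text{in type $C$},\qquad h\coloneqq \rk V-2\quad\text{in types $B$ and $D$}.
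\]

\begin{theorem}\label{theo:main}
\begin{enumerate}
\item The Kuznetsov--Polishchuk collection is a full exceptional collection on $\IGr(k,V)$ over $\ZZ$, and hence over every field.
\item Over a field of characteristic $0$ or $p\ge h-k$ it consists of equivariant vector bundles, and each of its blocks is strong.
\item Let $V$ be symplectic and $3\le k<n$. Over a field of characteristic $p$ with $k\le p\le 2n-k-2$, the collection contains an object which is not a shift of a sheaf.
\end{enumerate}
\end{theorem}

The main theorem of~\cite{GN} is the case of type $C$ and characteristic zero. In type $C$, for odd $k$ with $3\le k<n$ and a prime $p\ge k$, the collection thus consists of vector bundles if and only if $p\ge 2n-k$. For small $k$ the failure in (3) can be repaired by mutations.

\begin{theorem}\label{theo:small-k}
For $k\le 4$ and every $n\ge k$, the symplectic Grassmannian $\IGr(k,2n)$ has a full exceptional collection of equivariant vector bundles over $\ZZ$.
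\end{theorem}

One would like to have Theorem~\ref{theo:small-k} for all $k$, and we do not prove this. We also make no claim about the exceptional types in Conjecture~\ref{conjecture}.

\subsection{Kuznetsov--Polishchuk construction over the integers}\label{intro:KP}
We write weights in the usual coordinates, so that $\rho_i=h/2-i+1$, and put $\|\gamma\|=\max|\gamma_i|$. Let $X=\bG/\bP$ and let $\bL$ be the Levi quotient of $\bP$. By the weights of an equivariant bundle we mean those of its fiber at the base point. The dual $\cU^\vee$ of the tautological bundle has weights $\varepsilon_1,\dots,\varepsilon_k$, and $\cO(1)=\det\cU^\vee$. For an $\bL$-dominant weight $\gamma$, let $\cU^\gamma$ be the bundle associated with the dual Weyl module of $\bL$ of highest weight $\gamma$.

The blocks are indexed by the set $J=\ZZ\cap[0,k]$ in type $C$, and by $J=\frac12\ZZ\cap[0,k]$ in types $B$ and $D$. For $c\in J$ we put
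\[
t=\lfloor c\rfloor,\qquad w_t=h-k-t,\qquad b_c=\max\{b\in c+\ZZ\mid 2b\le k-t\}.
\]
The block $\B_c$ consists of the pairs $(\lambda;\mu)$ such that $\lambda$ is a Young diagram with at most $t$ rows and $\lambda_1\le w_t$, while $((c)^k;\mu)$ is an $\bL$-dominant weight with $\|\mu\|\le b_c$. We call $|\lambda|$ the \emph{size} of the pair, and set
\[
\cN_c^\mu\coloneqq\cU^{((c)^k;\mu)},\qquad \cU_c^{\lambda;\mu}\coloneqq\cU^{(\lambda+c;\mu)}=\Sigma^\lambda\cU^\vee\otimes\cN_c^\mu .
\]
These are the blocks of~\cite[Section~9]{KP}, with the last ones merged into a single block $\B_k$ as in~\cite{GN}. In type $B_n$ with $k=n$ the block $\B_k$ is empty.

The bundles $\cU_c^{\lambda;\mu}$ form an exceptional collection in the equivariant derived category; see Subsection~\ref{subsection:equivariant}. Let $\cA^{\bG}_{c,<d}$ be the subcategory generated there by those of size less than $d$. We define $\cE_c^{\lambda;\mu}$ to be the equivariant right mutation of $\cU_c^{\lambda;\mu}$ through $\cA^\bG_{c,<|\lambda|}$. It is characterized by the conditions
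\begin{equation}\label{eq:def-E}
\mathrm{Cone}(\cE_c^{\lambda;\mu}\to\cU_c^{\lambda;\mu})\in\cA^\bG_{c,<|\lambda|},\qquad \Ext^\bullet_\bG(\cE_c^{\lambda;\mu},\cA^\bG_{c,<|\lambda|})=0.
\end{equation}
The \emph{Kuznetsov--Polishchuk collection} consists of the images of these objects in $\Db(X)$. It is ordered first by increasing $c$, then by increasing size, and then by decreasing dominance order. In characteristic zero, distinct bundles of the same size are equivariantly orthogonal, so we recover the objects of~\cite{KP}. We denote by $\cA_c\subset\Db(X)$ the subcategory generated by the $\cU_c^{\lambda;\mu}$, or equivalently by the $\cE_c^{\lambda;\mu}$, and by $\cA$ the subcategory generated by all $\cA_c$.

\begin{example}
On a quadric ($k=1$) we have $\cA_0=\langle\cO\rangle$, the category $\cA_{1/2}$ is generated by the dual spinor bundles, and $\cA_1=\langle\cO(1),\dots,\cO(h-1)\rangle$.
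\end{example}

\subsection{Sketch of the proof of Theorem~\ref{theo:main}}
We mostly work over an algebraically closed field. Let $\cR_t\subset\Db(X)$ be the thick subcategory generated by all $\Sigma^\lambda\cU^\vee$ with at most $t$ rows, without any bound on $\lambda_1$. Let $\cN(e,b)$ be the thick subcategory generated by the equivariant bundles all of whose weights have the form $((e)^k;\eta)$ with $\|\eta\|\le b$. We enlarge $\cA_c$ to the thick subcategory generated by tensor products
\begin{equation}\label{eq:def-D}
\cD_c\coloneqq\cR_t\otimes\cN\bigl(c,\tfrac{k-t}{2}\bigr),\qquad t=\lfloor c\rfloor.
\end{equation}
As in~\cite{GN}, fullness is proved by induction on the block number. Our induction step, proved in Section~\ref{section:relations}, is the following.

\begin{theorem}\label{theo:step}
Let $c\in J$. If $\cD_e\subset\cA$ for all $e\in J$ with $e<c$, then $\cD_c\subset\cA$.
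\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Over an algebraically closed field the collection is exceptional by Propositions~\ref{prop:semiorthogonal} and~\ref{prop:exceptional}, so $\cA$ is admissible. Theorem~\ref{theo:step} gives $\cD_k\subset\cA$. Since $\cD_k$ contains $\cO(j)$ for all $j\ge k$, we get ${}^\perp\cA=0$, and the collection is full.

Over $\ZZ$, the objects and the complexes $\RHom$ between them commute with base change. A perfect complex vanishes if it vanishes on all geometric fibers. Hence the collection is exceptional over $\ZZ$ and its orthogonal is zero. This proves (1). Parts (2) and (3) are Theorem~\ref{theo:bundles} and Proposition~\ref{prop:sharp}.
\end{proof}

\subsection{Sketch of the proof of Theorem~\ref{theo:step}}
Let $\cQ=V/\cU$ and let $E$ be a vector space of dimension $t$. The bundle $\Lambda^\bullet(\cQ\otimes E)(-t)$ generates $\cR_t$. We deform it to a family of Clifford modules over the space of alternating or symmetric forms on $E$. The members of the family over nonzero forms are controlled by the earlier categories $\cD_e$. Pairing the family with an object orthogonal to $\cA$ therefore gives a complex supported at the origin. Its weights under $\GL(E)$ then force the bound $\lambda_1\le w_t$. This argument takes the place of the secondary staircase complexes of~\cite{GN}. We also need one relation between the twists of $\cD_e$, which comes from a characteristic-free form of their symplectic staircase complexes and from an orthogonal analogue.

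Clifford modules were used for quadrics and quadric fibrations by Kapranov~\cite{Kap} and Kuznetsov~\cite{Kuz}, and for $\dim E=1$ our bundles are of the kind used by Shah~\cite{Sh}. The idea of letting the form vary is suggested by the gauged linear sigma models of isotropic Grassmannians~\cite{GSZ}.

\subsection{Organization of the paper}
Section~\ref{section:preliminaries} contains background and a weight estimate that replaces the Borel--Bott--Weil theorem. In Section~\ref{section:KP} we prove exceptionality and Theorem~\ref{theo:main}(2). Section~\ref{section:Clifford} introduces the Clifford bundles and the staircase complexes, and Section~\ref{section:relations} uses them to prove Theorem~\ref{theo:step}. Theorems~\ref{theo:main}(3) and~\ref{theo:small-k} are proved in Section~\ref{section:small}. One computation is left to the appendix.

\subsection{Notation}
\begin{itemize}
\item $\Bbbk$, an algebraically closed field of characteristic $p\ge0$, over which we work from now on unless stated otherwise;
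\item $\bB\subset\bP$, the Borel subgroup of negative roots, and $\bU$, the unipotent radical of $\bP$;
\item $\bH_t\subset\bG$, the subgroup of the same type and of rank $n-t$ that corresponds to the last $n-t$ coordinates;
\item $\cQ=V/\cU$, of rank $R=\rk V-k$, and $\cS=\cU^\perp/\cU$;
\item $\YD_t^w$, the set of Young diagrams with at most $t$ rows and at most $w$ columns;
\item $\Sigma^\lambda$ and $\W^\lambda$, the Schur and Weyl functors, so that $\Sigma^{(d)}=S^d$ and $(\Sigma^\lambda\cU^\vee)^\vee=\W^\lambda\cU$;
\item $f_t\colon\IFl(t,k;V)\to\IGr(t,V)$ and $g_t\colon\IFl(t,k;V)\to X$, the projections, and $\cU_t$, the tautological bundle of rank $t$.
\end{itemize}
All functors are derived.

\section{Preliminaries}\label{section:preliminaries}
\subsection{Weyl modules}
Let $\Delta_\gamma$ and $\nabla_\gamma$ be the Weyl and dual Weyl modules of a reductive group. Besides Kempf's vanishing theorem, we use the following facts from~\cite[II.4--II.6]{Jan}.
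\begin{enumerate}
\item[(W1)] $\Ext^\bullet(\Delta_\gamma,\nabla_\delta)$ is $\Bbbk$ for $\gamma=\delta$ and zero otherwise, and $\Ext^\bullet(\nabla_\gamma,\nabla_\gamma)=\Bbbk$. If $\Ext^\bullet(\Delta_\gamma,M)\neq0$ or $\Ext^\bullet(M,\nabla_\gamma)\neq0$, then $M$ has a weight $\ge\gamma$.
\item[(W2)] A module $M$ lies in the triangulated hull of the $\nabla_\gamma$, and also in that of the $\Delta_\gamma$, with $\gamma$ in the convex hull of the weights of $M$.
\item[(W3)] Having a filtration by Weyl modules, or by dual Weyl modules, is preserved by tensor products and by restriction to Levi subgroups. In a Weyl filtration the larger highest weights can be put at the bottom.
\item[(W4)] (Strong linkage.) Let $\nu$ be the highest weight of a composition factor of the cohomology of the line bundle of weight $\gamma$ on the flag variety. Then $\nu$ is linked to $\gamma$ and $\nu+\rho\le(\gamma+\rho)^+$, where $x^+$ is the dominant Weyl conjugate of $x$.
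\end{enumerate}
By (W2), the category $\cN(e,b)$ is generated by the bundles $\cU^{((e)^k;\mu)}$ with $\|\mu\|\le b$.

\subsection{Equivariant bundles}\label{subsection:equivariant}
The groups $\Ext_\bG$ between equivariant bundles on $X$ are the groups $\Ext_\bP=\Ext_\bB$ between their fibers. If $\bU$ acts trivially on the fibers, there is a spectral sequence
\begin{equation}\label{eq:HS}
\Ext_\bL^i(M,M'\otimes H^j(\bU,\Bbbk))\Rightarrow\Ext_\bG^{i+j}(M,M').
\end{equation}
Define the degree of a weight as the sum of its first $k$ coordinates. A weight of $H^{>0}(\bU,\Bbbk)$ is a nonempty sum of positive roots that are not roots of $\bL$. Its first $k$ coordinates are therefore nonnegative, and its degree is positive. Thus, if $M$ and $M'$ are each concentrated in one degree, then
\begin{equation}\label{eq:degree}
\Ext_\bG^\bullet(M,M')=
\begin{cases}
0,&\deg M<\deg M';\\
\Ext^\bullet_\bL(M,M'),&\deg M=\deg M'.
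\end{cases}
\end{equation}
Together with (W1), this shows that the $\cU^\gamma$ form an equivariant exceptional collection.

Over $\ZZ$, the complex $\RHom_\bB$ between two lattices is the weight zero part of the normalized Hochschild complex of the unipotent radical of $\bB$. It is therefore perfect and commutes with base change. So the objects~\eqref{eq:def-E} are defined over $\ZZ$ and commute with base change as well.

\subsection{A weight estimate}
\begin{lemma}\label{lemma:estimate}
Let $t<n$, and let $\pi$ be a projection between flag varieties of $\bG$ whose fiber over the base point is a homogeneous space of $\bH_t$. Let $M$ be an equivariant bundle whose weights $\gamma$ satisfy $|\gamma_i+\rho_i|\le\rho_{t+1}+b$ for all $i>t$. Then every weight $\nu$ of a cohomology sheaf of $\pi_*M$ satisfies $|\nu_i|\le b$ for $i>t$, and shares its first $t$ coordinates with a weight of $M$. In particular, $\pi_*M=0$ if $b<0$.
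\end{lemma}
\begin{proof}
Pull $M$ back to the full flag variety of $\bH_t$ and filter it by line bundles. The first coordinate of a dominant weight of $\bH_t$ is monotone for the dominance order, and it bounds the absolute values of the coordinates of all weights of the corresponding simple module. So the first claim follows from (W4). The second holds because the roots of $\bH_t$ do not involve the first $t$ coordinates.
\end{proof}

\section{Properties of Kuznetsov--Polishchuk objects}\label{section:KP}
In this section we fix $c\in J$ and write $t=\lfloor c\rfloor$, $w=w_t$ and $b=b_c$. As in~\cite{KP}, the vanishing statements are checked on the smaller Grassmannian of $\bH_t$.

\subsection{Exceptionality}
Put $\Psi_\mu(M)\coloneqq f_{t*}g_t^*(M^\vee\otimes\cN_c^\mu)$. For $G\in\Db(\IGr(t,V))$ the projection formula gives
\begin{equation}\label{eq:adjunction}
\Ext^\bullet(M,g_{t*}f_t^*G\otimes\cN_c^\mu)=\Ext^\bullet(G^\vee,\Psi_\mu(M)).
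\end{equation}
By Kempf's theorem, $g_{t*}f_t^*\Sigma^\lambda\cU_t^\vee=\Sigma^\lambda\cU^\vee$ if $\lambda$ has at most $t$ rows. Hence
\begin{equation}\label{eq:Psi}
\Ext^\bullet(M,\cU_c^{\lambda;\mu})=\Ext^\bullet(\W^\lambda\cU_t,\Psi_\mu(M)),
\end{equation}
and the same holds for $\Ext_\bG$.

\begin{lemma}\label{lemma:pushforward}
Suppose that all weights $\gamma$ of an equivariant bundle $M$ on $X$ satisfy
\[
-w-1\le\gamma_i\le0\quad\text{for $i\le k$},\qquad |\gamma_j|\le k-t\quad\text{for $j>k$}.
\]
Then the weights of $f_{t*}g_t^*M$ have the form $(\gamma_1,\dots,\gamma_t;0)$, where $\gamma$ is a weight of $M$. If $t<k$ and all the inequalities are strict, then $f_{t*}g_t^*M=0$.
\end{lemma}
\begin{proof}
For $t=k$ there is nothing to prove. Otherwise apply Lemma~\ref{lemma:estimate}, using that $\rho_k-w-1=-\rho_{t+1}$ and $0\le\rho_j\le\rho_{t+1}-(k-t)$ for $j>k$.
\end{proof}

\begin{proposition}\label{prop:semiorthogonal}
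If $c'>c$, then $\Ext^\bullet(\cA_{c'},\cA_c)=0$.
\end{proposition}
\begin{proof}
Let $t'=\lfloor c'\rfloor$, and let $\gamma$ be a weight of $(\cU_{c'}^{\alpha;\eta})^\vee\otimes\cN_c^\mu$. Its first $k$ coordinates lie between $c-c'-w_{t'}\ge-w-\frac12$ and $c-c'<0$. The others are bounded in absolute value by $b_c+b_{c'}$. This sum is less than $k-t$, because either $t'>t$, or $t'=t$ and $b_{c'}\ne b_c$. By Lemma~\ref{lemma:pushforward} we get $\Psi_\mu(\cU_{c'}^{\alpha;\eta})=0$, and~\eqref{eq:Psi} applies.
\end{proof}

Let $\cK_d$ be the category of equivariant complexes on $\IGr(t,V)$ whose cohomology sheaves have only weights $(-\beta;0)$ with $\beta\in[0,w]^t$ and $|\beta|=d$. By (W2) it is generated by the $\W^\lambda\cU_t$ with $\lambda\in\YD_t^w$ and $|\lambda|=d$.

\begin{lemma}\label{lemma:K}
Let $M\in\cK_d$ and $M'\in\cK_{d'}$. Then
\begin{enumerate}
\item $\Ext^\bullet(M,M')=0$ if $d<d'$;
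\item $\Ext^\bullet(M,M')=\Ext_\bG^\bullet(M,M')$ if $d=d'$;
\item $\Ext_\bG^\bullet(M,M')=0$ if $d\ne d'$.
\end{enumerate}
The same is true if $w$ is replaced by any integer not exceeding $h-2t+1$.
\end{lemma}
\begin{proof}
By (W2), the object $M^\vee\otimes M'$ lies in the hull of the $\Sigma^\delta\cU_t^\vee$ with $\delta_t\ge-w$ and $|\delta|=d-d'$. Suppose that $\delta_t<0$. Since $w<h-2t+2=2\rho_t$, we have $|\delta_t+\rho_t|<\rho_t$. By Lemma~\ref{lemma:estimate} for $\bH_{t-1}$, the line bundle of weight $(\delta;0)$ on $\bG/\bB$ is acyclic. Thus
\begin{equation}\label{eq:acyclic}
H^\bullet(\IGr(t,V),\Sigma^\delta\cU_t^\vee)=0\qquad\text{if}\quad -w\le\delta_t<0.
\end{equation}
For $d\le d'$ the only remaining weight is $\delta=0$. This proves (1) and (2), and also (3) for $d<d'$. For $d>d'$ apply~\eqref{eq:degree} on $\IGr(t,V)$.
\end{proof}

\begin{proposition}\label{prop:exceptional}
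The objects $\cE_c^{\lambda;\mu}$ form an exceptional collection in $\Db(X)$.
\end{proposition}
\begin{proof}
Let $\cE=\cE_c^{\lambda;\mu}$ and $d=|\lambda|$. By Lemmas~\ref{lemma:pushforward} and~\ref{lemma:K}(3), each $\Psi_\eta(\cE)$ is a direct sum of objects of $\cK_0,\dots,\cK_d$. By~\eqref{eq:def-E} and~\eqref{eq:Psi}, the summands in $\cK_0,\dots,\cK_{d-1}$ are zero. Hence
\begin{equation}\label{eq:Psi-E}
\Psi_\eta(\cE)\in\cK_d.
\end{equation}
Now Lemma~\ref{lemma:K} and~\eqref{eq:Psi} show that $\Ext^\bullet(\cE,\cU_c^{\alpha;\eta})=0$ for $|\alpha|<d$, and so $\Ext^\bullet(\cE,\cE_c^{\alpha;\eta})=0$ for $|\alpha|<d$. For $|\alpha|=d$ they give, together with~\eqref{eq:degree},
\begin{equation}\label{eq:same-size}
\Ext^\bullet(\cE,\cE_c^{\alpha;\eta})=\Ext^\bullet(\cE,\cU_c^{\alpha;\eta})=\Ext_\bG^\bullet(\cE,\cU_c^{\alpha;\eta})=\Ext_\bL^\bullet(\nabla_{(\lambda+c;\mu)},\nabla_{(\alpha+c;\eta)}).
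\end{equation}
It remains to apply (W1).
\end{proof}

\subsection{Description of the exceptional objects}
The next construction is a variant of the pushforward formulas of~\cite{Fon} and~\cite[Section~4]{GN}. It works in every characteristic. Let $\Delta_c^{\nu;\eta}$ be the bundle associated with the Weyl module of $\bL$ of highest weight $(\nu+c;\eta)$.

\begin{proposition}\label{prop:P}
For $(\lambda;\mu)\in\B_c$ there is an equivariant vector bundle $\cP^{\lambda;\mu}$ such that
\begin{enumerate}
\item there is a surjection $\cP^{\lambda;\mu}\to\Delta_c^{\lambda;\mu}$ whose kernel is filtered by bundles $\Delta_c^{\nu;\eta}$ with $(\nu;\eta)\in\B_c$ and $\nu\subsetneq\lambda$;
\item $\Ext_\bG^\bullet(\cP^{\lambda;\mu},\cA^\bG_{c,<|\lambda|})=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\hat\mu=((b)^k;\mu)$, let $\Delta_{\hat\mu}$ be the corresponding Weyl module of $\bG$, and put
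\[
I=\W^\lambda\cU^\vee\otimes\cO(c-b)\otimes\Delta_{\hat\mu}.
\]
By (W3), the fiber of $I$ has a Weyl filtration over $\bL$. All weights of $\Delta_{\hat\mu}$ lie in $[-b,b]^n$. Hence the highest weights $(\nu+c;\eta)$ of the factors satisfy $\nu_i\le\lambda_i$ and $\|\eta\|\le b$. There is exactly one factor with $\nu=\lambda$, and it has $\eta=\mu$.

Consider the weight spaces in which one of the first $k$ coordinates is less than $c$. Their sum is $\bU$-stable, so the $\bL$-submodule $I'$ that they generate is a $\bP$-submodule. By (W3), it is the part of the filtration formed by the factors with $\nu_k<0$. Thus $\cP^{\lambda;\mu}\coloneqq I/I'$ satisfies (1).

Let $(\alpha;\eta)\in\B_c$ with $|\alpha|<|\lambda|$. The first $k$ coordinates of the weights of $\cU_c^{\alpha;\eta}\otimes H^\bullet(\bU,\Bbbk)$ are at least $c$. By~\eqref{eq:HS} and (W1), we get $\Ext_\bG^\bullet(I',\cU_c^{\alpha;\eta})=0$.

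It remains to prove the same vanishing for $I$. By (W2) it is enough to show that the space
\[
\Ext_\bG^\bullet(\Delta_{\hat\mu}\otimes\cO,\cU^\theta)=\Ext_\bB^\bullet(\Delta_{\hat\mu},\Bbbk_\theta),\qquad \theta=(\delta+b;\eta),
\]
is zero when $\delta_1\ge\dots\ge\delta_k\ge-w$ and $|\delta|<0$. Suppose it is not. The right side shows that $\theta\le\hat\mu$, so all $\delta_i\le0$. The left side, with (W1) and (W4), shows that $\hat\mu+\rho\le x^+$ for $x=\theta+\rho$. Since $k-t<2b+2$, we have $w<2(b+\rho_k)$. As $\delta_k<0$, this gives
\[
|x_i|\le b+\rho_i\quad\text{for $i<k$},\qquad |x_j|<b+\rho_k\quad\text{for $j\ge k$}.
\]
So the sum of the first $k$ coordinates of $x^+$ is less than that of $\hat\mu+\rho$, a contradiction.
\end{proof}

\begin{theorem}\label{theo:bundles}
If $p=0$ or $p\ge h-k$, then $\cE_c^{\lambda;\mu}\simeq\cP^{\lambda;\mu}$, and these vector bundles form a strong exceptional collection in $\cA_c$.
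\end{theorem}
\begin{proof}
We first check that the Weyl modules of the block are simple; we may assume $p>0$. The hook lengths of $\nu\in\YD_t^w$ are at most $w+t-1=h-k-1$, so $\nu$ is a $p$-core. A Young diagram of the same size linked to $\nu$ has the same $p$-core, and hence equals $\nu$. By (W4), we get $\W^\nu\simeq\Sigma^\nu$. If $\|\eta\|\le b$, the pairing of $\eta+\rho$ with a coroot of $\bH_k$ is at most $2(b+\rho_{k+1})\le h-k\le p$. So $\eta$ lies in the closure of the lowest alcove, and its Weyl module is simple.

Thus $\Delta_c^{\nu;\eta}\simeq\cU_c^{\nu;\eta}$ for all $(\nu;\eta)\in\B_c$, and Proposition~\ref{prop:P} says that $\cP^{\lambda;\mu}$ satisfies~\eqref{eq:def-E}.

The generators of $\cK_d$ are now mutually orthogonal. By~\eqref{eq:Psi}, \eqref{eq:Psi-E} and~\eqref{eq:same-size}, the object $\Psi_\eta(\cE_c^{\lambda;\mu})$ is $\Sigma^\lambda\cU_t$ for $\eta=\mu$ and zero otherwise. The bundle $\Sigma^\alpha\cU_t^\vee\otimes\Sigma^\lambda\cU_t$ has no higher cohomology by (W3), \eqref{eq:acyclic} and Kempf's theorem. Hence $\Ext^{>0}(\cE_c^{\lambda;\mu},\cU_c^{\alpha;\eta})=0$ for all $(\alpha;\eta)\in\B_c$. Strongness follows from Proposition~\ref{prop:P}(1).
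\end{proof}

\section{Clifford bundles and staircase complexes}\label{section:Clifford}
\subsection{Reminder: Koszul complexes}
Let $E$ be a vector space of dimension $t$. The Cauchy filtration of $S^d(\cU^\vee\otimes E^\vee)$ has factors $\Sigma^\lambda\cU^\vee\otimes\Sigma^\lambda E^\vee$ with $|\lambda|=d$; see~\cite[Section~2.3]{Wey}. Taking weight spaces, we see that $\cR_t$ is generated by the tensor products of $t$ symmetric powers of $\cU^\vee$. In particular, $\cR_s\otimes\cR_t\subset\cR_{s+t}$. The Koszul complex
\begin{equation}\label{eq:Koszul}
0\to\Lambda^d(\cQ^\vee\otimes E^\vee)\to\Lambda^d(V^\vee\otimes E^\vee)\otimes\cO\to\dots\to S^d(\cU^\vee\otimes E^\vee)\to0
\end{equation}
shows that
\begin{equation}\label{eq:Lambda}
\Lambda^{Rt-d}(\cQ\otimes E)(-t)\simeq\Lambda^d(\cQ^\vee\otimes E^\vee)\otimes(\det E)^{R}\in\cR_t.
\end{equation}

\subsection{Clifford bundles}
Let $\omega$ be the bilinear form on $V$. In types $B$ and $D$ it is the polarization of a quadratic form $q$, and in type $C$ we put $q=0$. Let $\Pi$ be the space of alternating forms on $E$ in type $C$, and of symmetric bilinear forms on $E$ in types $B$ and $D$. Thus $\Pi^\vee=\Lambda^2E$ or $\Pi^\vee=S^2E$, and in both cases
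\begin{equation}\label{eq:det}
\det\Pi^\vee=(\det E)^{R-1-w_t}.
\end{equation}
Every $\varphi\in\Pi$ defines a quadratic form on $V\otimes E$ by
\[
q_\varphi\Bigl(\sum v_i\otimes e_i\Bigr)=\sum_iq(v_i)\varphi(e_i,e_i)+\sum_{i<j}\omega(v_i,v_j)\varphi(e_i,e_j),
\]
and $\cU\otimes E$ is isotropic for this form. Let $\Cl_\varphi$ be its Clifford algebra. We define the \emph{Clifford bundle} by
\[
\cG_\varphi\coloneqq(\Cl_\varphi\otimes\cO_X)\big/\Cl_\varphi\cdot(\cU\otimes E).
\]
As $\varphi$ varies, these form a $\GL(E)$-equivariant vector bundle $\cG$ on $X\times\Pi$. The standard filtration of the Clifford algebra induces a filtration of $\cG$ with associated graded $\Lambda^\bullet(\cQ\otimes E)\boxtimes\cO_\Pi$. The restriction of $\cG$ to $\varphi=0$ is $\Lambda^\bullet(\cQ\otimes E)$.

\begin{lemma}\label{lemma:spinor}
Let $\varphi\neq0$, and suppose that either $t=1$, or $t=2$ and $\varphi$ is alternating. Then $\cG_\varphi$ is an iterated extension of equivariant bundles whose weights have the form $((t/2)^k;\eta)$ with $\|\eta\|\le t/2$.
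\end{lemma}
\begin{proof}
The form $q_\varphi$ is nondegenerate, except when $t=2$, $p=2$ and $\bG$ has type $B$. In that case $\omega$ has a one-dimensional radical $V_0$, and $q_\varphi$ descends to a nondegenerate form on $(V/V_0)\otimes E$. The powers of the ideal generated by $V_0\otimes E$ filter $\cG_\varphi$ by copies of the bundle defined in the same way from $(V/V_0)\otimes E$. So we may assume that $q_\varphi$ is nondegenerate.

Since $\bG$ is simply connected, its action lifts to a homomorphism $\sigma\colon\bG\to\mathrm{Spin}(q_\varphi)\subset\Cl_\varphi^\times$. For an isotropic subspace $U$ we have
\[
\Cl_\varphi\cdot(gU\otimes E)=\Cl_\varphi\cdot(U\otimes E)\cdot\sigma(g)^{-1}.
\]
Hence right multiplication by $\sigma(g)^{-1}$ is an equivariant structure on $\cG_\varphi$.

To find its weights, write the quadratic space as the orthogonal sum of its zero weight space and of $t$ hyperbolic planes with weights $\pm\varepsilon_i$ for each $i$. On the Clifford algebra of such a plane, both left and right multiplication have weights $\pm\varepsilon_i/2$. For $i\le k$ we pass to a simple quotient module, on which right multiplication acts by a character. Conjugation acts on this quotient with weights $0$ and $\varepsilon_i$, so the character is $\varepsilon_i/2$. The lemma follows.
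\end{proof}

\begin{proposition}\label{prop:fibers}
If $\varphi\ne0$, then $\cG_\varphi(-t)\in\cR_{t-s}\otimes\cN(-\frac s2,\frac s2)$ for some $s\in\{1,2\}$ with $s\le t$. In type $C$ we have $s=2$.
\end{proposition}
\begin{proof}
Write $\varphi=\varphi_1\perp\varphi_2$, where $\varphi_1$ is a nonzero form on a line if $\varphi$ is not alternating, and a nonzero alternating form on a plane otherwise. Let $s$ be its rank. Then $\cG_\varphi\simeq\cG_{\varphi_1}\otimes\cG_{\varphi_2}$. Apply Lemma~\ref{lemma:spinor} to the first factor, and~\eqref{eq:Lambda} to the associated graded of the second.
\end{proof}

\subsection{Staircase complexes}
Let $k<n$. On $Z=\IFl(k,k+1;V)$ consider the line bundle $\ell=\cU_{k+1}/\cU\subset\cQ$, and put $r=h-k$.

\begin{lemma}\label{lemma:complex}
In types $B$ and $D$ there is an exact sequence on $Z$
\begin{equation}\label{eq:staircase}
0\to\ell^{r}\to F_1\otimes\ell^{r-1}\to\dots\to F_{r-1}\otimes\ell\to\cT\otimes\ell\to\cO(1)\to0.
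\end{equation}
Here each $F_j$ is pulled back from a bundle on $X$ filtered by exterior powers of $\cQ$, and $\cT$ has an equivariant structure with weights $((\frac12)^{k+1};\pm\frac12,\dots,\pm\frac12)$. In type $C$ there is such a sequence with the term $\cT\otimes\ell$ omitted.
\end{lemma}
\begin{proof}
In type $C$ we have $r=R$, and we take the Koszul complex of $\ell\subset\cQ$.

In types $B$ and $D$ we have $r=R-2$. Let $F_j\subset\Cl(V)/\Cl(V)\,\cU$ and $F'_j\subset\Cl(V)/\Cl(V)\,\cU_{k+1}$ be the subbundles spanned by the products of $j,j-2,\dots$ vectors. They are filtered by the bundles $\Lambda^{j-2i}\cQ$ and $\Lambda^{j-2i}(\cQ/\ell)$, respectively. Right multiplication by $\ell$ gives sequences
\[
0\to F'_{j-1}\otimes\ell\to F_j\to F'_j\to0,
\]
which are exact because they are exact on the associated graded. We splice those with $j\le R-3$ with the sequence
\[
0\to F'_{R-3}\to F'_{R-1}\to\det(\cQ/\ell)\to0,
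\]
and tensor by $\ell$. This gives~\eqref{eq:staircase} with $\cT=F'_{R-1}$. The bundle $\cT$ is the even or odd part of $\Cl(V)/\Cl(V)\,\cU_{k+1}$, so the proof of Lemma~\ref{lemma:spinor} provides the required equivariant structure.
\end{proof}

\begin{proposition}\label{prop:staircase}
Let $k<n$, and let $((e)^k;\mu)$ be an $\bL$-dominant weight with $\mu_1=b=k/2$. Then $\cU^{((e)^k;\mu)}(1)$ lies in the thick subcategory generated by
\[
\cN(e,b),\qquad\Lambda^\bullet\cQ\otimes\cN(e,b-1),\qquad\cN(e+\tfrac12,b-\tfrac12),
\]
where the last category is omitted in type $C$.
\end{proposition}
\begin{proof}
Let $\cM$ be the bundle on $Z$ associated with the dual Weyl module of highest weight $((e)^k;\mu)$. Tensor~\eqref{eq:staircase} by $\cM$ and push it forward along $\pi\colon Z\to X$. By Kempf's theorem the last term becomes $\cU^{((e)^k;\mu)}(1)$.

The weights of $\cM\otimes\ell^i$ have the form $((e)^k,b-i,\eta)$ with $\|\eta\|\le b$. Since $r=2(b+\rho_{k+1})$, Lemma~\ref{lemma:estimate} for $\bH_k$ gives
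\[
\pi_*(\cM\otimes\ell^r)\in\cN(e,b),\qquad\pi_*(\cM\otimes\ell^i)\in\cN(e,b-1)\quad\text{for $0<i<r$}.
\]
The weights of $\cM\otimes\cT\otimes\ell$ have the form $((e+\frac12)^k,b-\frac12,\eta)$ with $\|\eta\|\le b+\frac12$. By the same lemma, its pushforward lies in $\cN(e+\frac12,b-\frac12)$.
\end{proof}

In type $C$ and characteristic zero, the complex obtained in this proof is a twist of the symplectic staircase complex of~\cite{GN}.

\section{Relations generated by staircase complexes and Clifford bundles}\label{section:relations}
By Section~\ref{section:KP} the subcategory $\cA$ is admissible. So an object $M$ lies in $\cA$ if and only if $\Ext^\bullet(F,M)=0$ for all $F\in{}^\perp\cA$.

\begin{proposition}\label{prop:twist}
Let $e,e+1\in J$. If $\cD_{e'}\subset\cA$ for all $e'\in J\cap[e,e+1]$, then $\cD_e(1)\subset\cA$.
\end{proposition}
\begin{proof}
Let $t=\lfloor e\rfloor$ and $b=(k-t)/2$. We need to show that $\cR_t\otimes\cN_e^\mu(1)\subset\cA$ whenever $\|\mu\|\le b$. If $k=n$ or $\mu_1<b$, this category is contained in $\cD_{e+1}$. So let $k<n$ and $\mu_1=b$.

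The bundles $\Sigma^\lambda\cU_t^\vee$ generate $\Db(\IGr(t,V))$. Therefore $\cR_t\otimes M\subset\cA$ if and only if $f_{t*}g_t^*(F^\vee\otimes M)=0$ for all $F\in{}^\perp\cA$. Equivalently,
\begin{equation}\label{eq:fiberwise}
H^\bullet(Y,(F^\vee\otimes M)|_Y)=0
\end{equation}
for all such $F$ and all fibers $Y\simeq\IGr(k-t,V')$ of $f_t$.

By hypothesis and~\eqref{eq:Lambda}, condition~\eqref{eq:fiberwise} holds for $M$ in $\cN(e,b)$ and in $\Lambda^\bullet\cQ\otimes\cN(e,b-1)$. In types $B$ and $D$ it also holds for $M\in\cN(e+\frac12,b-\frac12)$. The generators of the categories $\cN(\cdot,\cdot)$ on $X$ restrict to the corresponding generators on $Y$, and the quotient bundle of $Y$ is a direct summand of $\cQ|_Y$. Hence Proposition~\ref{prop:staircase}, applied to $Y$, gives~\eqref{eq:fiberwise} for $M=\cN_e^\mu(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:step}]
Let $t=\lfloor c\rfloor$. If $t=0$, then $\cD_c=\cA_c$, so let $t\ge1$. Fix $F\in{}^\perp\cA$ and a bundle $\cN_c^\mu$ with $\|\mu\|\le b_c$, and put
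\[
\Phi(-)\coloneqq\RHom(F,-\otimes\cN_c^\mu).
\]
We must show that $\Phi$ vanishes on $\cR_t$. Suppose it does not. Let $E$ have dimension $t$, and consider the $\GL(E)$-equivariant perfect complex $C=\Phi(\cG(-t))$ on $\Pi$. Its derived fiber at the origin is
\[
C_0=\Phi(\Lambda^\bullet(\cQ\otimes E)(-t)).
\]
Below, weights and degrees refer to the action on cohomology of the diagonal torus and of the center of $\GL(E)$.

\emph{Step 1: $C_0\neq0$, and its part of top degree has a weight with a coordinate less than $R-w_t$.}
Let $d$ be the least size of a diagram $\lambda$ with at most $t$ rows and $\Phi(\Sigma^\lambda\cU^\vee)\neq0$. Choose the lexicographically largest such $\lambda$ of size $d$. Since $F\in{}^\perp\cA_c$, we have $\lambda_1>w_t$. By the Cauchy filtration, $\Phi(S^j(\cU^\vee\otimes E^\vee))$ is zero for $j<d$, and has the weight $(-\lambda_1,\dots,-\lambda_t)$ for $j=d$. By~\eqref{eq:Koszul}, the same is true for $\Phi(\Lambda^j(\cQ^\vee\otimes E^\vee))$. By~\eqref{eq:Lambda}, the top degree of $C_0$ is $Rt-d$, and the weight $(R-\lambda_1,\dots,R-\lambda_t)$ occurs in that degree.

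\emph{Step 2: all coordinates of the weights of $C$ are at least $1$.}
The weight space of $C_0$ of weight $(a_1,\dots,a_t)$ is $\Phi(\bigotimes_i\Lambda^{a_i}\cQ(-1))$, where all $a_i\ge0$. If some $a_i$ is zero, the tensor product lies in $\cR_{t-1}(-1)$, and the weight space vanishes because $\cD_{c-1}\subset\cA$. So the claim holds for $C_0$. It follows for $C$, since $C$ has a filtration with associated graded $C_0\otimes S^\bullet\Pi^\vee$ and the weights of $\Pi^\vee$ have nonnegative coordinates.

\emph{Step 3: $C$ is supported at the origin.}
Let $\varphi\neq0$. By Proposition~\ref{prop:fibers},
\[
\cG_\varphi(-t)\otimes\cN_c^\mu\in\cR_{t-s}\otimes\cN\bigl(c-\tfrac s2,\tfrac{k-t+s}{2}\bigr)=
\begin{cases}
\cD_{c-2}(1),&s=2;\\
\cD_{c-1/2},&s=1,\ c=t;\\
\cD_{c-3/2}(1),&s=1,\ c=t+\frac12.
\end{cases}
\]
In each case the category lies in $\cA$, by hypothesis and Proposition~\ref{prop:twist}. So the derived fiber of $C$ at $\varphi$ is zero.

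By Steps 1 and 3, the cohomology of $C$ is nonzero and finite-dimensional. So it has a part $C^{\mathrm{top}}$ of top degree. Computing $C_0$ with the Koszul resolution of the origin of $\Pi$, we see that the part of top degree of $C_0$ is
\[
C^{\mathrm{top}}\otimes\det\Pi^\vee[\dim\Pi].
\]
By Step 2 and~\eqref{eq:det}, all coordinates of its weights are at least $R-w_t$. This contradicts Step~1.
\end{proof}

\section{Symplectic Grassmannians in small characteristic}\label{section:small}
In this section $V$ is symplectic, so $h=2n$ and $c=t$.

\subsection{An exceptional object that is not a sheaf}
\begin{proposition}\label{prop:sharp}
Let $3\le k<n$ and $k\le p\le2n-k-2$. Then for some $j\le b_1$ the object $\cE=\cE_1^{(p);(j)}$ has at least two nonzero cohomology sheaves.
\end{proposition}
\begin{proof}
Note that $p$ is odd, $p\le w_1$, and $2b_1<p$. Take $j$ from Lemma~\ref{lemma:euler} and put $N=\cN_1^{(j)}=S^j\cS(1)$. Since $j<p$, its fiber is also a Weyl module. Let $\pr$ be the left adjoint of the inclusion of $\cA^\bG_{1,<p}$ into the equivariant derived category, and put
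\[
M=\Fr^*\cU^\vee\otimes N,
\]
where $\Fr$ is the Frobenius morphism.

We claim that $\pr(M)$ is nonzero and has cohomology only in degrees $\le-2$. It is nonzero by Lemma~\ref{lemma:euler}. By Lemma~\ref{lemma:pushforward} we have $\Psi_\eta(M)\in\cK_0\oplus\cK_p$. So, by~\eqref{eq:Psi} and Lemma~\ref{lemma:K}, $\Ext^\bullet_\bG(M,\cU_1^{(i);\eta})=0$ for $0<i<p$. Hence $\pr(M)$ lies in the equivariant hull of the bundles $\cN_1^\eta$, and so does its highest nonzero cohomology sheaf $N'$. If $N'$ sits in degree $-l$, then $\Ext_\bG^l(M,N')\neq0$. By~\eqref{eq:HS} we have $l\ge1$ and
\[
\Ext^1_\bG(M,N')=\Hom_\bL(M,N'\otimes H^1(\bU,\Bbbk)).
\]
As $p$ is odd and $k<n$, the space $H^1(\bU,\Bbbk)=\Hom(\bU,\mathbb G_a)$ is the sum of the iterated Frobenius twists of the fiber of $\cU^\vee\otimes\cS$. Each of its weights of degree $p$ has an entry $\pm p$ among the last $n-k$ coordinates. Since $2b_1<p$, the space above is zero. Thus $l\ge2$, and the claim follows.

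The symmetrization map $S^p\cU^\vee\to\W^{(p)}\cU^\vee$ has kernel and cokernel $\Fr^*\cU^\vee$. Let $\cP'$ be the pullback along this map of the surjection $\cP^{(p);(j)}\to\W^{(p)}\cU^\vee\otimes N$ of Proposition~\ref{prop:P}. Since $\W^{(i)}\simeq S^i$ for $i<p$, the vector bundle $\cP'$ is an extension of $\cU_1^{(p);(j)}$ by an object of $\cA^\bG_{1,<p}$. Moreover, $\pr(\cP^{(p);(j)})=0$, and the map $\cP'\to\cP^{(p);(j)}$ has kernel and cokernel $M$. We obtain exact triangles
\[
\cE\to\cP'\to\pr(\cP'),\qquad \pr(M)\to\pr(\cP')\to\pr(M)[-1].
\]
By the second one, the lowest nonzero cohomology sheaf of $\pr(M)$ survives in $\pr(\cP')$. By the first one, $\cE$ then has cohomology in a negative degree. It also has cohomology in degree zero, since no weight of $\cU_1^{(p);(j)}$ occurs in $\pr(\cP')$.
\end{proof}

\subsection{Mutated blocks}
\begin{proposition}\label{prop:mutated}
If $t\le2$ or $t\ge k-1$, then over $\ZZ$ the category $\cA_t$ is generated by an exceptional collection of equivariant vector bundles.
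\end{proposition}
\begin{proof}
For $t=0$ the mutation~\eqref{eq:def-E} is trivial. For $t\ge k-1$ we have $b_t=0$ and $w_t\le h-2k+1$, so it is trivial by Lemma~\ref{lemma:K} applied on $X$.

Let $t\in\{1,2\}$. For $d=|\lambda|$, let $\cH^{\lambda;\mu}[d]$ be the left mutation in $\Db(X)$ of $\cE_t^{\lambda;\mu}$ through the objects of the block of smaller size. The $\cH^{\lambda;\mu}$ are equivariant and defined over $\ZZ$. Ordered by decreasing size, they form a full exceptional collection in $\cA_t$. It is enough to show that they are vector bundles over each field $\Bbbk$.

By Lemma~\ref{lemma:K} and (W1), the bundles $\Sigma^\lambda\cU_t^\vee$ with $\lambda\in\YD_t^{w_t}$ form an exceptional collection on $\IGr(t,V)$. Let $\cC$ be the category they generate, and let $G_\lambda[d]$ be the left mutation of $\Sigma^\lambda\cU_t^\vee$ through those of smaller size. Then
\begin{equation}\label{eq:dual}
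\Ext^\bullet(\W^\alpha\cU_t^\vee,G_\lambda)=
\begin{cases}
\Bbbk[-|\lambda|],&\alpha=\lambda;\\
0,&\alpha\neq\lambda,
\end{cases}
\end{equation}
for $\alpha\in\YD_t^{w_t}$. By~\eqref{eq:adjunction} and Lemma~\ref{lemma:pushforward}, the object $g_{t*}f_t^*G_\lambda[d]\otimes\cN_t^\mu$ is right orthogonal to the objects of the block of size less than $d$. It also agrees with $\cU_t^{\lambda;\mu}$ modulo those objects. Therefore
\[
\cH^{\lambda;\mu}\simeq g_{t*}f_t^*G_\lambda\otimes\cN_t^\mu.
\]

Let $K_\lambda=\W^{\lambda^T}(V/\cU_t)^\vee$, where $\lambda^T$ is the transposed diagram. The dual of a Schur complex~\cite[Section~2.4]{Wey} is a right resolution of $K_\lambda$, whose terms are filtered by bundles $\Sigma^\alpha\cU_t^\vee$ with $\alpha\subset\lambda$. Hence $K_\lambda\in\cC$, and by Kempf's theorem $g_{t*}f_t^*K_\lambda\simeq\W^{\lambda^T}\cQ^\vee$ is a vector bundle.

On the ordinary Grassmannian $\Gr(t,V)$, the bundle $K_\lambda$ satisfies~\eqref{eq:dual} for all $\alpha\in\YD_t^{2n-t}$. This is the duality of exceptional collections of~\cite{BLV}, applied to $\Gr(2n-t,V^\vee)$. For $t=1$ it follows that $G_\lambda\simeq K_\lambda$.

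For $t=2$ the variety $\IGr(2,V)$ is a hyperplane section of $\Gr(2,V)$, and $w_2+1\le2n-2$. Put $\lambda^-=(\lambda_1-1,\lambda_2-1)$. On $\IGr(2,V)$ the space $\Ext^\bullet(\W^\alpha\cU_2^\vee,K_\lambda)$ is then $\Bbbk[-d]$ for $\alpha=\lambda$, is $\Bbbk[1-d]$ for $\alpha=\lambda^-$, and is zero for all other $\alpha\in\YD_2^{w_2}$. Decomposing $K_\lambda$ with respect to the collection $(G_\alpha)$, we get a triangle
\[
G_{\lambda^-}[-1]\to K_\lambda\to G_\lambda,
\]
whose first term is zero if $\lambda_2=0$. By induction, $G_\lambda$ is an iterated extension of bundles $K_\nu$. So $g_{t*}f_t^*G_\lambda$ is a vector bundle, and hence so is $\cH^{\lambda;\mu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:small-k}]
If $k\le4$, every $t$ satisfies $t\le2$ or $t\ge k-1$. Apply Proposition~\ref{prop:mutated} and Theorem~\ref{theo:main}(1).
\end{proof}

\begin{remark}
The argument for $t=2$ uses that $\IGr(2,V)$ is cut out by a section of a line bundle. For $t\ge3$ one has to use the exterior powers of $\Lambda^2\cU_t$ instead. Higher $\Ext$ groups over $\GL_t$ can then contribute, and the argument no longer produces vector bundles.
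\end{remark}

\appendix
\section{An Euler characteristic computation}
\begin{lemma}\label{lemma:euler}
Let $V$ be symplectic, $3\le k<n$ and $k\le p\le2n-k-2$. There are an integer $0\le j\le b_1$ and a Young diagram $\mu\in\YD_{n-k}^{b_1}$ such that
\[
\Ext^\bullet_\bG(\Fr^*\cU^\vee\otimes\cN_1^{(j)},\cN_1^\mu)\neq0.
\]
\end{lemma}
\begin{proof}
We show that the Euler characteristic is nonzero. It depends only on characters, so it can be computed by Bott's rule. Put $m=n-k$, and write the character of $\nabla_{(j)}\otimes\nabla_\mu$ as a sum of characters of dual Weyl modules $\nabla_\eta$ of $\mathrm{Sp}_{2m}$. The Euler characteristic is a sum over these $\eta$ and over $1\le i\le k$. A term is $\pm1$ if the absolute values of the coordinates of $(-p\varepsilon_i;\eta)+\rho$ are $1,\dots,n$ in some order, and is zero otherwise.

Since $p$ is odd, $\eta$ contributes exactly when the set $\{\eta_1+m,\dots,\eta_m+1\}$ is obtained from $\{1,\dots,m\}$ by replacing one element $u$ with an element $y=p\pm u$ of $[m+1,n]$. Its contribution is then $\pm1$, coming from the index $i$ with $\rho_i=y$. In each of the following cases exactly one summand $\eta$ contributes.
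\begin{itemize}
\item Let $p>2m$ and $a=p-2m$, so that $a$ is odd and $a\le k-2$. Take $j=(a-1)/2$ and $\mu=((a+1)/2)$. The summand $\eta=(a)$ contributes, with $u=m$ and $y=p-m$. All other summands have $\eta_1+m<p-m$.
\item Let $p<2m$ and $p\ne m+1$, and put $u=|m+1-p|$. Take $j=0$ and $\mu=(1^{m+1-u})$. The only summand is $\eta=\mu$, and it contributes with $y=m+1$.
\item Let $p=m+1$. Take $j=1$ and $\mu=(1^m)$. The summands are $(2,1^{m-1})$ and $(1^{m-1})$. The first contributes, with $u=1$ and $y=m+2$. The second has $u=2$ and $y=p$, so it does not.\qedhere
\end{itemize}
\end{proof}

\end{document}
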